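\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Qq}{\mathbb Q}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

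\begin{document}

\title{Projective moduli of fibered varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct projective moduli spaces of fibered varieties, with fibers and base of any dimension and with no auxiliary polarization. A fibration is regarded as an algebraically integrable foliation $\Ff$, and is polarized by $K_X+\lambda K_\Ff$. We show that the klt objects of fixed volume and bounded leaf degree form a dense open substack of a proper Deligne--Mumford stack, whose boundary parametrizes semi-log canonical foliated varieties. The CM class is ample on its coarse moduli space.

The proof rests on three results for algebraically integrable adjoint foliated structures: inversion of adjunction along fibers, stable reduction over bases of any dimension, and semipositivity of the relative adjoint canonical divisor.
\end{abstract}

\maketitle
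\tableofcontents

\section{Introduction}

All varieties are defined over $\mathbb C$.

\subsection*{Background}
Canonically polarized varieties have projective moduli spaces. This is the outcome of the KSBA program \cite{Kol23}, which combines stable reduction, boundedness \cite{Kar00,HMX18} and positivity \cite{Kol90,KP17,PX17,Fuj18}.

For varieties that carry a fibration, much less is known. Abramovich and Vistoli compactified the moduli of fibered surfaces by twisted stable maps \cite{AV00,AV02}, a method in which the base is a curve. Moduli of Calabi--Yau fibrations have been constructed using polarizations, or over curves \cite{Bir22,HH25,ISZ25}. One cannot simply apply the KSBA theory to the total space, since it may be rational even when the fibers are of general type.

Cascini, Liu, Spicer and Svaldi \cite{CLSS26} proposed an intrinsic approach. They replace a fibration by its foliation $\Ff$ and study the divisor $tK_\Ff+(1-t)K_X$ for $0<t<1$. Its minimal model program was developed in \cite{Cas24,Cas25}. With moduli in view, they proved that a bound on its volume implies birational boundedness. In this paper we construct the moduli spaces.

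\subsection{Moduli of fibered varieties}
Fix a rational number $\lambda>0$, which corresponds to $t=\lambda/(1+\lambda)$. A \emph{structure} $(X,\Ff,B)$ consists of a normal variety, an algebraically integrable foliation and a divisor $B\ge0$ such that
\[
L:=K_X+\lambda K_\Ff+B
\]
is $\Qq$-Cartier. If $L$ is ample and $\Ff$ has rank $r$, the \emph{leaf degree} is $L^r\cdot F$, where $F$ is the closure of a general leaf. When $\Ff$ is induced by a morphism and $B=0$, it equals $(1+\lambda)^r\vol(K_F)$.

Fix integers $d\ge r\ge1$ and $p\ge1$ with $p\lambda\in\mathbb Z$, and positive numbers $v,w$. Let $\Mm$ be the class of projective klt structures such that
\[
\dim X=d,\quad \operatorname{rank}\Ff=r,\quad pB\text{ is integral},\quad L\text{ is ample},\quad L^d=v,
\]
and the leaf degree is at most $w$.

The limits of these objects are not normal, so we describe a structure in a way that makes sense on any scheme. If $mL$ is Cartier and $m\lambda\in\mathbb Z$, then evaluating forms on $\Ff$ gives a map
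\begin{equation}\label{eq:theta}
\theta\colon(\Omega_X^d)^{\otimes m}\otimes(\Omega_X^r)^{\otimes m\lambda}\longrightarrow\Ll,\qquad \Ll=\Oo_X(mL),
\end{equation}
which determines $\Ff$ and $B$. Let $\Pp_m$ be the algebraic stack of all \emph{triples} $(X,\Ll,\theta)$, where $X$ is a projective scheme, $\Ll$ is ample and $\theta$ is any map as in \eqref{eq:theta}. A triple is \emph{stable} if $X$ is demi-normal and, on each component of its normalization, the triple comes from a log canonical structure. See Definition~\ref{def:stable}.

\begin{alphthm}[Projective moduli]\label{thm:A}
Let $m$ be sufficiently divisible, and give the closure of $\Mm$ in $\Pp_m$ its reduced structure. Then the stable triples in this closure form an open substack $\Mb$, and:
\begin{enumerate}
\item $\Mb$ is a proper Deligne--Mumford stack;
\item $\Mm$ is the klt locus of $\Mb$, and it is open and dense;
\item the coarse moduli space $\overline M$ of $\Mb$ is projective.
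\end{enumerate}
\end{alphthm}

In particular, $\Mm$ has a quasi-projective coarse moduli space. When $r=d$ the members of $\Mm$ are klt stable pairs, and we recover their compactification by KSBA limits.

The closest earlier result is due to Spicer, Svaldi and Velazquez \cite{SSV25}. They proved that their functor of stable foliated surfaces is a Deligne--Mumford stack, locally of finite type. Boundedness theorems for foliated surfaces appear in \cite{SS23,CZ26}. These works do not assume algebraic integrability, but they are confined to dimension two. For Fano adjoint foliated structures, valuative criteria are proved in \cite{Pap26}.

\subsection{Stable reduction}
Properness comes from the following theorem. Because the base may have any dimension, the theorem also bounds the limits.

\begin{alphthm}[Stable reduction]\label{thm:B}
Let $X^\circ\to S^\circ$ be a projective morphism with connected fibers onto a smooth variety. Let $(X^\circ,\Ff^\circ,B^\circ)$ be a klt structure such that $\Ff^\circ$ is tangent to the fibers and $L^\circ$ is relatively ample.
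\begin{enumerate}
\item After shrinking $S^\circ$ and making a finite base change, the family extends to a flat family over a smooth projective variety $S$, all of whose fibers are stable and Cohen--Macaulay.
\item Over a smooth curve, an extension with stable fibers is unique.
\end{enumerate}
\end{alphthm}

\subsection{Positivity}
Let $f\colon\mathcal X\to\Mb$ be the universal family. Its \emph{CM class} is
\[
\Lambda:=f_*\bigl(c_1(\Ll)^{d+1}\bigr).
\]
It is represented by a line bundle, the leading term of the Knudsen--Mumford expansion of $\det f_*\Ll^{\otimes k}$.

\begin{alphthm}[Positivity]\label{thm:C}
For $m$ sufficiently divisible, $\Ll$ is nef on $\mathcal X$, the vector bundle $f_*\Ll$ is nef on $\Mb$, and $\Lambda$ descends to an ample $\Qq$-line bundle on $\overline M$.
\end{alphthm}

\section{Consequences and outline of the proofs}

\subsection*{Stable families}
Theorem~\ref{thm:A} applies to the families that motivated \cite{CLSS26}, whenever their general fiber is klt.

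\begin{cor}\label{cor:families}
Let $X\to T$ be a stable family over a smooth projective variety, with $\dim X=d$ and $\vol(K_X+\lambda K_{X/T})=v$. Suppose that the general fiber $F$ is klt of dimension $r$, and that $(1+\lambda)^r\vol(K_F)\le w$. Then the ample model of $K_X+\lambda K_{X/T}$, with its induced foliation, is a point of $\Mm$. If $K_T$ is ample, this model is $X$ itself.
\end{cor}

\begin{proof}
The variety $X$ is klt \cite[Corollary~4.56]{Kol23}. The induced foliation is lc and its canonical divisor is $K_{X/T}$; see the proof of \cite[Theorem~A]{CLSS26}. So $(X,\Ff,0)$ is klt, and it has a klt ample model by Theorem~\ref{thm:known}(1). Passing to this model does not increase the degree of the adjoint divisor on a general leaf. The last assertion holds because $K_{X/T}$ is nef \cite{Fuj18} and relatively ample.
\end{proof}

By \cite[Theorem~A]{CLSS26}, the volume above is positive for every family of maximal variation once $\lambda$ exceeds a constant depending only on $d$.

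\begin{ex}
Let $X\to\mathbb P^1$ be a Lefschetz pencil of plane curves of degree $n\ge4$. Let $H$ be the pullback of a line and $F$ a fiber. Then
\[
K_X+\lambda K_\Ff\equiv(1+\lambda)(n-3)H+(\lambda-1)F,
\]
which is ample for $\lambda>1$. So for each rational $\lambda>1$, Theorem~\ref{thm:A} gives a projective compactification of the moduli of these pencils, although $X$ is rational.
\end{ex}

\subsection*{Outline of the proofs}
The overall plan is that of Karu \cite{Kar00}. We apply weak semistable reduction to a family and take a relative ample model. Two points need care.

First, the model must be toroidal both over the base and over the space of leaves. We therefore toroidalize a tower of two morphisms.

Second, on the ample model neither $K_X$ nor $K_\Ff$ need be $\Qq$-Cartier, and there is no vanishing theorem for $K_\Ff$. We increase $\lambda$ slightly and continue the minimal model program. This gives a crepant model $Y\to X$ on which $-K_Y$ is relatively nef. On $Y$ we can use the classical theory of locally stable families and Kawamata--Viehweg vanishing.

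For positivity we choose a base without rational curves and apply the foliated cone theorem to all fiber powers of the family. This combines Viehweg's fiber product trick \cite{Vie83} with the idea, from \cite{ACSS21}, of deducing semipositivity from a cone theorem. We then adapt Koll\'ar's ampleness lemma \cite{Kol90} so that it records $\theta$, and pass to the CM class in the spirit of \cite{PX17}.

The boundedness of $\Mm$ is deduced from \cite[Theorem~10.1]{CLSS26} by the method of Hacon--M\textsuperscript{c}Kernan--Xu \cite{HMX13,HMX18}. Our proof of inversion of adjunction is modelled on the classical one by relative minimal models. The map \eqref{eq:theta} combines Koll\'ar's description of a boundary by a map $\omega^{\otimes m}\to\Ll$ \cite{Kol13} with the description of a foliation by its Pfaff field; compare \cite{SSV25}.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} fixes notation and states the results we quote. Sections~\ref{sec:inv} and~\ref{sec:red} prove Theorem~\ref{thm:B}. Section~\ref{sec:pos} treats semipositivity and Section~\ref{sec:bdd} boundedness. Theorems~\ref{thm:A} and~\ref{thm:C} are proved in Sections~\ref{sec:stack} and~\ref{sec:proj}. Section~\ref{sec:disc} lists what remains open.

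\section{Preliminaries}\label{sec:prelim}

\subsection{Adjoint foliated structures}
Write $K_X^\lambda:=K_X+\lambda K_\Ff$. We fix rational generators of $\det T_X$ and $\det\Ff$. Then $K^\lambda$ is an actual divisor on every birational model, and sections are rational functions. We write $\overline D\le\overline{D'}$ if the pullbacks of $D$ and $D'$ to a common model satisfy this inequality. In auxiliary arguments $B$ may have real coefficients, and $\lambda$ may be changed.

For a prime divisor $E$ over $X$, put
\[
e(E):=\begin{cases}1&\text{if $E$ is $\Ff$-invariant},\\1+\lambda&\text{otherwise}.\end{cases}
\]
If $E$ lies on a model $\pi\colon X'\to X$, its log discrepancy is
\[
A(E,L):=\mult_E(K_{X'}^\lambda-\pi^*L)+e(E).
\]
We say that the structure, or $L$, is \emph{lc} if all these numbers are non-negative, and \emph{klt} if their infimum is positive. These are the notions of \cite{CLSS26} for the adjoint foliated structure $(X,\Ff,B/(1+\lambda),t)$. A prime divisor on $X$ satisfies $A(E,L)=e(E)-\mult_EB\le e(E)$.

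We use the following known results.

\begin{thm}\label{thm:known}
Let $(X,\Ff,B)$ be a structure, projective over a quasi-projective variety $U$.
\begin{enumerate}
\item \cite[Theorems~2.1.1 and~2.1.5]{Cas25} Suppose that $X$ is $\Qq$-factorial and $L$ is klt. One can run an $L$-MMP over $U$ with scaling of an ample divisor $H$. It ends with a good minimal model if $L$ is big over $U$, and with a Mori fiber space if $L$ is not pseudo-effective over $U$. The same holds for $L+\epsilon H$ with $\epsilon>0$.
\item \cite[Theorem~1.3]{Cas24} If $X$ is projective and $L$ is lc and non-negative on every rational curve, then $L$ is nef.
\item \cite[Theorem~1.8]{Cas24}, \cite[Section~4]{CLSS26} Let $D$ be an invariant component of $B$ with coefficient one, and let $D^\nu$ be its normalization. Then $L|_{D^\nu}=K_{D^\nu}^\lambda+B_D$ is the adjoint divisor of a structure on $D^\nu$. It is lc if $L$ is lc.
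\item \cite[Proposition~3.3]{Cas24}, \cite[Proposition~9.1]{Cas25} Suppose that $X$ is $\Qq$-factorial, and write $B=\sum b_DD$. If $L$ is lc (resp.\ klt), then the pair $\bigl(X,\sum\frac{b_D}{e(D)}D\bigr)$ is lc (resp.\ klt).
\end{enumerate}
\end{thm}

The identification in (3) is defined at the generic point of $D$, by the residue and by restricting a local generator $\xi$ of $\det\Ff$. Where $X$ and $D$ are smooth,
\begin{equation}\label{eq:diff}
B_D=(B-D)|_D+\lambda\operatorname{div}(\xi|_D).
\end{equation}
Here $\operatorname{div}$ denotes the divisorial part of the zero scheme.

\subsection{Toroidal models}
We call $(V,\Xi,\Ff)$ \emph{log regular} if $(V,\Xi)$ is toroidal and $\Ff_{\log}:=\Ff\cap T_V(-\log\Xi)$ is a subbundle of $T_V(-\log\Xi)$. In that case we set
\[
L^{\log}:=K_V^\lambda+\sum_{D\subset\Xi}e(D)D=K_V+\Xi-\lambda c_1(\Ff_{\log}).
\]

By weak toroidalization \cite[Theorem~2.1]{AK00}, \cite[Theorem~1.1]{ADK13}, every structure has a \emph{toroidal resolution}. This is a projective birational morphism $V\to X$, together with a toroidal morphism of snc pairs $(V,\Xi)\to(T,\Xi_T)$ that induces $\Ff$. We may require $\Xi$ to contain the exceptional divisors and the preimage of a given proper closed subset. A toroidal resolution is log regular, because $\Ff_{\log}$ is the relative logarithmic tangent bundle. The lc places of $(V,\Xi)$ are called \emph{toroidal divisors}.

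\begin{lem}\label{lem:tor}
Let $(V,\Xi,\Ff)$ be log regular.
\begin{enumerate}
\item $L^{\log}$ is lc. If $V$ is $\Qq$-factorial, then $K_V^\lambda+\sum_{D\subset\Xi}b_DD$ is klt whenever $b_D<e(D)$ for every $D$.
\item On a toroidal resolution, $A(E,L^{\log})=0$ if $E$ is toroidal, and $A(E,L^{\log})\ge e(E)$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi$ generate $\det\Ff_{\log}$ near the center of $E$. Let $o(E)$ be its order along $E$ as a rational section of $\bigwedge^rT(-\log E)$. Let $a(E)\ge0$ be the log discrepancy of the pair $(V,\Xi)$. Then
\[
A(E,L^{\log})=a(E)-\lambda\,o(E).
\]
There is a local logarithmic $r$-form $\alpha$ with $\alpha(\xi)=1$. It is still logarithmic along $E$, so $o(E)\le0$. Thus $L^{\log}$ is lc. Subtracting positive multiples of all components of $\Xi$ gives log discrepancies at least $c\,(a(E)+\ord_E\Xi)$ for some $c>0$. As $V$ is klt, this proves (1).

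Toroidal blow-ups preserve the logarithmic tangent bundle, so $a(E)=o(E)=0$ for toroidal $E$. For any other $E$ we have $a(E)\ge1$, which settles the invariant case. A non-invariant $E$ dominates $T$. Over the generic point of $T$ the discrepancies of $\Ff$ and of $V$ agree, so $A(E,L^{\log})=(1+\lambda)a(E)$.
\end{proof}

\subsection{Families}
Let $m$ be a positive integer with $m\lambda\in\mathbb Z$.

\begin{defn}\label{def:stable}
A \emph{triple} over a scheme $S$ consists of a flat proper morphism $f\colon X\to S$ of finite presentation, an $f$-ample line bundle $\Ll$, and a map
\[
\theta\colon(\Omega_{X/S}^d)^{\otimes m}\otimes(\Omega_{X/S}^r)^{\otimes m\lambda}\to\Ll .
\]
Here $\Omega^k_{X/S}$ is the sheaf of K\"ahler $k$-forms. Triples form a stack $\Pp_m$.

A triple over $\mathbb C$ is \emph{stable} if the following hold.
\begin{enumerate}
\item $X$ has pure dimension $d$, satisfies $S_2$, and is at worst nodal in codimension one.
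\item Each component $X_j$ of the normalization carries an lc structure, with adjoint divisor $L_j$, and an isomorphism $\Ll|_{X_j}\cong\Oo(mL_j)$ that identifies $\theta$ with the map \eqref{eq:theta} on a dense open set.
\end{enumerate}
\end{defn}

The stack of polarized schemes is algebraic and locally of finite type, with separated diagonal of finite type \cite{Sta}. Since $\Ll$ is flat over $S$, the choices of $\theta$ form an affine scheme of finite type over it. Hence $\Pp_m$ has the same properties.

A \emph{structure over} a smooth variety $S$ is a structure with a projective morphism $f\colon X\to S$ whose fibers are tangent to $\Ff$, in the sense that $\Ff\subset T_{X/S}$. Put $L_{/S}:=L-f^*K_S$. Suppose that $f$ is flat with reduced fibers and that $mL_{/S}$ is Cartier and $f$-ample. Then we get a triple with $\Ll=\Oo(mL_{/S})$. Indeed, $\theta$ is defined on the smooth locus of $f$, and it extends because $X$ is normal.

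\begin{lem}\label{lem:generic}
Let $X\to S$ be a flat projective morphism to a variety, with a relative polarization.
\begin{enumerate}
\item Let $\Ff\subset T_{X/S}$ be a foliation. Suppose that, on a dense set of fibers, its general leaves are algebraic of degree at most $w$. Then $\Ff$ is algebraically integrable, and its general leaves have degree at most $w$.
\item Let $(X,\Ll,\theta)$ be a triple over $S$. Suppose that a dense set of its fibers come from structures of leaf degree at most $w$. After shrinking $S$, it comes from a structure over $S$. Every fiber then comes from the restricted structure, which has the same boundary coefficients and has leaf degree at most $w$. A fiber is klt if and only if the total space is.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In the relative Chow variety of $r$-cycles of degree at most $w$, consider the subvarieties that meet the regular locus of $\Ff$ and are tangent to $\Ff$. They form a constructible set. Their union is constructible and dense in $X$, so it contains a dense open set.

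(2) We may assume that $S$ is smooth and that the fibers are normal. At a smooth point of $X\to S$, consider the condition that $\theta$ be a multiple of $\xi_0^{\otimes m}\otimes\xi^{\otimes m\lambda}$, with $\xi_0$ a $d$-vector and $\xi$ a decomposable $r$-vector. This condition is closed and holds on a dense set, so it holds everywhere. The distribution defined by $\xi$ is involutive by density, and algebraically integrable by (1). Then $\theta$ is the natural map multiplied by a section, whose divisor we call $mB$.

Over a dense open subset of $S$, a toroidal resolution restricts to a toroidal resolution of each fiber, with the same crepant coefficients and the same numbers $e(D)$. Lemma~\ref{lem:tor}(1) gives the last assertion.
\end{proof}

\section{Inversion of adjunction and uniqueness of limits}\label{sec:inv}

In this section we prove Theorem~\ref{thm:B}(2). Throughout, $0\in C$ is a smooth pointed affine curve.

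\begin{prop}\label{prop:inv}
Let $(X,\Ff,B)$ be a structure over $C$. Suppose that $X_0$ is reduced and has no component in common with $B$. Let $L_j$ be the adjoint divisors obtained from $L+X_0$ by adjunction to the components $X_j$ of $X_0^\nu$.
\begin{enumerate}
\item If $L$ is klt outside $X_0$ and every $L_j$ is lc, then $L+X_0$ is lc.
\item If every $L_j$ is klt, then $L$ is klt over a punctured neighborhood of $0$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1.} We construct a relative minimal model.

Take a toroidal resolution $(V,\Xi)\to X$ such that $\Xi$ contains the preimages of $\Supp B$ and $X_0$. After shrinking $C$, every component $D$ of $\Xi$ dominates $C$ or lies over $0$. Write the pullback of $L+X_0$ as $K_V^\lambda+\sum c_DD$. For a small $\delta\in(0,1)$, put
\[
b_D:=\begin{cases}1&\text{if $D$ lies over $0$},\\ \min\{\max\{c_D,0\},\,e(D)-\delta\}&\text{otherwise}.\end{cases}
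\]
In case (1), choose $\delta$ so that $b_D\ge c_D$ for all horizontal $D$. In case (2), choose $\delta$ smaller than all log discrepancies of the $L_j$.

Let $L_V:=K_V^\lambda+\sum b_DD$. Divisors over $0$ are invariant. So by Lemma~\ref{lem:tor}, $L_V$ is lc, and it becomes klt after we subtract a small multiple of the fiber over $0$. That fiber is numerically trivial over $X$. Thus we may run an $L_V$-MMP over $X$. It ends with $\pi\colon Y\to X$, where $Y$ is $\Qq$-factorial and klt. The divisor $L_Y$ is $\pi$-nef, lc, and klt outside $Y_0$.

Let $G:=\pi^*(L+X_0)-L_Y$. Since $\pi_*G\ge0$, the negativity lemma \cite[Lemma~3.39]{KM98} shows that $G\ge0$ and that $\Supp G$ is a union of fibers of $\pi$. If $G$ is disjoint from $Y_0$, both assertions follow.

\medskip
\textbf{Step 2.} We assume that $G$ meets $Y_0$ and derive a contradiction.

In this case $G$ meets the strict transform $Y_j$ of some $X_j$, and it does not contain $Y_j$. Let $E$ be a component of $G|_{Y_j^\nu}$, and let $D$ be a component of $G$ containing the image of $E$. We claim that
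\begin{equation}\label{eq:local}
A(E,L_Y|_{Y_j^\nu})\le e(D)-b_D .
\end{equation}

Near a general point of the image of $E$, the klt variety $Y$ has quotient singularities. Pass to the local smooth cover, which is \'etale in codimension one. By the Riemann--Hurwitz formula \cite[Lemma~3.4]{Dru21}, this multiplies the left side of \eqref{eq:local} by a positive integer. So we may assume that $Y$ is smooth. The pair $(Y,Y_j+\epsilon D)$ is lc for small $\epsilon>0$ by Theorem~\ref{thm:known}(4). Hence $Y_j$ is smooth at a general point of $E$, and \eqref{eq:diff} applies. The term $b_DD|_{Y_j}$ contributes at least $b_D$ to the coefficient of $E$. This proves \eqref{eq:local} when $e(E)\le e(D)$.

It remains to treat the case where $D$ is invariant and $E$ is not. Let $g$ be a local equation of $D$, let $y$ be a local equation of $E$ in $Y_j$, and let $\xi$ generate $\det\Ff$. The contraction of $\xi$ with $dg/g$ is regular. So the contraction of $\xi|_{Y_j}$ with $dy/y$ is regular. As $E$ is not invariant, $\xi|_{Y_j}$ must vanish along $E$. This contributes a further $\lambda$ in \eqref{eq:diff}, and \eqref{eq:local} follows.

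Since $E$ appears in $G|_{Y_j^\nu}$, we get $A(E,L_j)<e(D)-b_D$. We also have $c_D>b_D$. In case (1), $D$ therefore lies over $0$, and $A(E,L_j)<0$. In case (2), we get $A(E,L_j)<\delta$. Both are contradictions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(2)]
Let $(X,\Ll,\theta)$ and $(X',\Ll',\theta')$ be two extensions over $C$ with stable special fibers. The varieties $X$ and $X'$ are normal, since the special fibers are reduced. The maps $\theta$ and $\theta'$ are non-zero at the generic points of these fibers. So they come from structures whose boundaries contain no component of a special fiber. By Proposition~\ref{prop:inv}(1), $L+X_0$ and $L'+X_0'$ are lc.

For a component $D$ of $X_0'$ we have $A(D,L+X_0)\ge0=A(D,L'+X_0')$. This says that $\ord_DL\le\ord_DL'$. Hence $H^0(X,kmL)\subset H^0(X',kmL')$ for all $k$. By symmetry these spaces are equal. Taking $\operatorname{Proj}$ extends the given isomorphism to $X\cong X'$. It identifies $L$ with $L'$, and therefore $\theta$ with $\theta'$.
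\end{proof}

\section{Stable reduction}\label{sec:red}

In this section we prove Theorem~\ref{thm:B}(1), and we keep its notation. Let $d$ be the relative dimension.

\begin{lem}\label{lem:wss}
After a generically finite base change, there are a projective snc pair $(S,\Xi_S)$ and a projective toroidal morphism $f\colon(V,\Xi)\to(S,\Xi_S)$ with the following properties.
\begin{enumerate}
\item $V$ is $\Qq$-factorial, and $f$ is flat with reduced fibers.
\item There is a birational morphism of generic fibers $V_\eta\to X_\eta^\circ$. The divisor $\Xi$ contains its exceptional divisors and the strict transform of $B^\circ_\eta$.
\item $\Ff_{\log}$ is a subbundle of the relative logarithmic tangent bundle of $f$.
\item $S$ contains no rational curve.
\end{enumerate}
\end{lem}

\begin{proof}
Compactify the family over a projective base $S_1$. Take a toroidal resolution $V_1\to T_1$ over $S_1$. Apply weak toroidalization to $T_1\to S_1$ and the boundary of $T_1$. This gives a toroidal morphism $T_2\to S_2$ and a birational morphism of log schemes $T_2\to T_1$.

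Let $V_2$ be the fiber product $V_1\times_{T_1}T_2$ in fine saturated log schemes. It is birational to $V_1$, and it is log smooth over $T_2$. So $V_2\to S_2$ is toroidal and satisfies (2). It satisfies (3) because $\Ff_{\log}$ is the relative logarithmic tangent bundle of $V_2\to T_2$.

By \cite[Sections~4 and~5]{AK00}, toroidal modifications and a finite base change make this morphism flat with reduced fibers over an snc base $S_3$. A simplicial subdivision without new rays makes the total space $\Qq$-factorial and keeps these properties.

Finally, embed $S_3$ in some $\mathbb P^N$. Choose a finite surjection from an abelian variety to $\mathbb P^N$, and compose it with a general automorphism of $\mathbb P^N$. Let $S$ be a component of the preimage of $S_3$. By Kleiman's transversality theorem, $S$ and the preimage of the boundary form an snc pair. Being contained in an abelian variety, $S$ satisfies (4). Base change to $S$ preserves (1).

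Each of these operations is a toroidal modification or a base change of log schemes. So the relative logarithmic tangent bundle and its subbundle pull back, and (3) is preserved.
\end{proof}

We write $f$ for the morphism to $S$ from any model, and $L_Y$ for the pushforward of $L_V$ to a model $Y$.

\begin{proof}[Proof of Theorem~\ref{thm:B}(1)]
\textbf{Step 1.} We construct two models of the family.

On $V_\eta$, write the pullback of $L^\circ$ as $K^\lambda+\sum c_DD$. Let $B_V$ be the closure of $\sum\max\{c_D,0\}D$, and put $L_V:=K_V^\lambda+B_V$. For $\tau\ge0$ put
\[
L_V^\tau:=L_V+\tau(L_V-K_V)=K_V+(1+\tau)\lambda K_\Ff+(1+\tau)B_V .
\]
For small $\tau$, this is a klt structure with parameter $(1+\tau)\lambda$, by Lemma~\ref{lem:tor}.

Run an $L_V$-MMP over $S$, and let $X\to S$ be the ample model. Its generic fiber is $X_\eta^\circ$. This MMP is also an $L_V^{\tau_0}$-MMP for some small rational $\tau_0>0$. Continue it by an $L^{\tau_0}$-MMP over $X$; the new steps are $L$-trivial. We obtain
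\[
V\dashrightarrow Y\xrightarrow{\ \pi\ }X,
\]
where $Y$ is $\Qq$-factorial and klt, $L_Y=\pi^*L_X$, and $L_Y^{\tau_0}$ is semiample over $X$. Since $L_Y^{\tau_0}\sim_{\Qq,X}-\tau_0K_Y$, the divisor $-K_Y$ is semiample over $X$. After decreasing $\tau_0$, we have
\begin{equation}\label{eq:tau}
L_Y^\tau\text{ is nef over }S\quad\text{and}\quad\overline{L_Y^\tau}\le\overline{L_V^\tau}\qquad\text{for }0\le\tau\le\tau_0 .
\end{equation}

\medskip
\textbf{Step 2.} We apply adjunction to a fiber.

Fix $s\in S$ and work near $s$. Enlarge $\Xi_S$ to an snc divisor $\Sigma=\Sigma_1+\dots+\Sigma_n$, where $n=\dim S$ and $\bigcap\Sigma_l=\{s\}$. Adding $f^*\Sigma$ to the boundary of $V$ is a base change of log schemes, so the result is still log regular. The divisor $f^*\Sigma$ is reduced, and $B_V$ is horizontal. Thus $L_V+f^*\Sigma$ is lc. Hence $L_Y+f^*\Sigma$ and $L_X+f^*\Sigma$ are lc.

Every component of $f^*\Sigma$ on $X$ is invariant, so its total coefficient is at most one. Therefore a component of $f^*\Sigma_1$ has coefficient exactly one, and it lies in no other $f^*\Sigma_l$. Apply Theorem~\ref{thm:known}(3) to its normalization, and repeat with $f^*\Sigma_2,\dots,f^*\Sigma_n$. We find that $X_s$ has pure dimension $d$, and that the last step produces lc structures on normal varieties finite over its components. The same argument shows that $Y_s$ has pure dimension $d$.

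\medskip
\textbf{Step 3.} We show that $X\to S$ is flat with demi-normal fibers.

The pair $(Y,f^*\Sigma)$ is lc by Theorem~\ref{thm:known}(4). Take a general effective $\Delta_Y\sim_{\Qq,X}-K_Y$, and put $\Delta:=\pi_*\Delta_Y$. Then $(X,\Delta)$ is klt and $(X,\Delta+f^*\Sigma)$ is lc. By \cite[Theorem~4.54]{Kol23}, the morphisms $Y\to S$ and $(X,\Delta)\to S$ are locally stable near $s$: they are flat, with semi-log canonical fibers. In particular $X_s$ is reduced and demi-normal. It is Cohen--Macaulay because $X$ is. For $m$ sufficiently divisible, we obtain a triple $(X,\Oo(mL_{X/S}),\theta)$ over $S$.

\medskip
\textbf{Step 4.} We identify the fibers of this triple.

Let $x$ be a generic point of $X_s$. Then $f$ is smooth at $x$. Let $\xi$ generate $\det\Ff$ at $x$, and let $E$ be the divisor obtained by blowing up $x$. It is an lc place of $(X,f^*\Sigma)$, and vector fields tangent to the fibers are logarithmic along it. Therefore
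\[
0\le A(E,L_X+f^*\Sigma)\le-\lambda\ord_x\xi-\mult_xB_X .
\]
So $\xi$ does not vanish at $x$, and $x\notin\Supp B_X$. It follows that the varieties found in Step 2 are the components of $X_s^\nu$. It also follows that, at their generic points, the iterated adjunction is just restriction of $\theta$. Hence the fiber over $s$ is stable.
\end{proof}

\section{Semipositivity}\label{sec:pos}

We keep the notation of Section~\ref{sec:red}. A superscript $(k)$ denotes the $k$-th fiber power over $S$. For a divisor $D$, we let $D^{(k)}$ be the sum of its pullbacks by the $k$ projections.

\begin{prop}\label{prop:nef}
The divisor $L_{X/S}$ is nef. For all sufficiently divisible $m$, the sheaf $f_*\Oo_X(mL_{X/S})$ is a nef vector bundle.
\end{prop}

\begin{proof}
The morphism $Y^{(k)}\to S$ is locally stable \cite[Proposition~2.12]{BHPS13}, and its generic fiber is klt. So $Y^{(k)}$ is klt \cite[Corollary~4.56]{Kol23}. It carries the product foliation, which is algebraically integrable.

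Fix a rational $\tau\in[0,\tau_0]$, and put $\lambda':=(1+\tau)\lambda$. Outside a subset of codimension two in $Y$, the morphism $f$ is smooth and $\Ff$ is regular. The projections are flat, so
\[
N_k:=(L_{Y/S}^\tau)^{(k)}+f^*K_S
\]
is the adjoint divisor of a structure on $Y^{(k)}$ with parameter $\lambda'$.

We claim that $N_k$ is lc. The variety $V^{(k)}$ is toroidal over $S$ \cite[Lemma~6.2]{AK00}. The direct sum of the pullbacks of $\Ff_{\log}$ is a subbundle of its relative logarithmic tangent bundle. So $V^{(k)}$ is log regular. Its divisor $L^{\log}$, for the parameter $\lambda'$, is at least $(L_{V/S}^\tau)^{(k)}+f^*K_S$. By \eqref{eq:tau} we get $\overline{N_k}\le\overline{L^{\log}}$, and the claim follows from Lemma~\ref{lem:tor}.

Every rational curve in $Y^{(k)}$ lies in a fiber over $S$, and $N_k$ is nef over $S$. By Theorem~\ref{thm:known}(2), $N_k$ is nef. Restricting to the diagonal shows that $kL_{Y/S}^\tau+f^*K_S$ is nef for every $k$. Hence $L_{Y/S}^\tau$ is nef. The case $\tau=0$ is the first assertion.

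Now let $m>1+1/\tau_0$ be such that $mL_{X/S}$ is Cartier. The divisor
\[
P:=mL_{Y/S}-K_{Y/S}=\Bigl(m-1-\frac1{\tau_0}\Bigr)L_{Y/S}+\frac1{\tau_0}L_{Y/S}^{\tau_0}
\]
is nef, and it is big over $S$. By Kawamata--Viehweg vanishing, $\Oo_Y(mL_{Y/S})$ has no higher direct images. So $\mathcal E:=f_*\Oo_Y(mL_{Y/S})=f_*\Oo_X(mL_{X/S})$ is locally free, and
\[
\mathcal E^{\otimes k}\otimes\omega_S=f_*\Oo\bigl(K_{Y^{(k)}}+P^{(k)}\bigr).
\]
Let $H$ be very ample on $S$. For $l\ge1$, the divisor $P^{(k)}+lf^*H$ is nef and big. Kawamata--Viehweg vanishing on $Y^{(k)}$ then shows that $\mathcal E^{\otimes k}\otimes\omega_S((n+1)H)$ is $0$-regular, hence globally generated. The twist does not depend on $k$, so $\mathcal E$ is nef.
\end{proof}

\section{Boundedness of the interior}\label{sec:bdd}

The purpose of this section is to place $\Mm$ in finitely many families to which Theorem~\ref{thm:B} applies.

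\begin{prop}\label{prop:bdd}
There are finitely many klt structures over smooth varieties, as in Theorem~\ref{thm:B}, whose fibers are exactly the members of $\Mm$.
\end{prop}

\subsection{Invariance of volumes}
Let $(W,\Theta)\to(T,\Theta_T)$ be a toroidal morphism of snc pairs, both projective over a smooth variety $S$. Assume that all strata of both pairs are smooth over $S$, and that the strata of $(W,\Theta)$ have irreducible fibers. Let $\Ff$ be the induced foliation. Then every $W_s\to T_s$ is toroidal. The toroidal divisors over the fibers $W_s$ correspond to one another, and the numbers $e(\cdot)$ agree.

\begin{lem}\label{lem:vol}
Let $L=K_W^\lambda+B$, where $B=\sum_{D\subset\Theta}b_DD$ and $0\le b_D\le e(D)$. Then $\vol(L|_{W_s})$ is independent of $s$.
\end{lem}

\begin{proof}
By continuity we may assume that all $b_D<e(D)$. We may also assume that $S$ is a curve through a given point $0$ and a very general point. Put $L_0:=L|_{W_0}$. By semicontinuity it suffices to prove $\vol(L_0)\le\vol(L_\eta)$, and we may assume that $L_0$ is big.

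By Lemma~\ref{lem:tor}(2), the divisors $E$ over $W_0$ with $A(E,L_0)<e(E)$ are toroidal, and there are finitely many of them. Extract them by toroidal blow-ups of $W$, and replace the negative crepant coefficients by zero. This changes neither volume. It also creates no new such $E$: log discrepancies are linear on each cone, and a non-invariant toroidal divisor has its center only in non-invariant components.

Next, lower each $b_D$ by the minimum of $b_D$ and the coefficient of $D|_{W_0}$ in Nakayama's negative part $N_\sigma(L_0)$. This preserves $\vol(L_0)$ and does not increase $\vol(L_\eta)$. We have arranged the following.
\begin{itemize}
\item[($*$)] If $A(E,L_0)<e(E)$, then $E$ is a divisor on $W_0$ that is not contained in $N_\sigma(L_0)$.
\end{itemize}

Let $W\dashrightarrow Y$ be a sequence of steps of an $L$-MMP over $S$. We claim that it is an isomorphism near the generic point of every divisor as in ($*$), and that its inverse is an isomorphism near every codimension one point of $Y_0$. The claim implies that $L_Y|_{Y_0^\nu}$ is the pushforward of $L_0$ and has the same sections.

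Assume the claim for $Y$, and let $Y\dashrightarrow Y^+$ be the next step. Let $E$ be a divisor as in ($*$). If $E$ lay in the contracted locus, it would be covered by $L_Y$-negative curves, and so it would lie in $N_\sigma(L_0)$. This is excluded.

Now suppose that a prime divisor $E$ on $(Y_0^+)^\nu$ maps into the locus where $Y^+\dashrightarrow Y$ is not an isomorphism. By the negativity lemma, its log discrepancy increases strictly at this step. By Theorem~\ref{thm:known}(3), the new value is at most $e(E)$. So $A(E,L_0)<e(E)$, which contradicts the previous paragraph. The claim is proved.

In particular $L_Y|_{Y_0^\nu}$ is big, so no $L$-MMP ends with a Mori fiber space. Thus $L$ is pseudo-effective over $S$. Let $H$ be a general ample divisor and $\epsilon>0$. The $(L+\epsilon H)$-MMP with scaling of $H$ is an $L$-MMP, and it ends with a good minimal model $Y$. Therefore
\[
\vol(L_\eta+\epsilon H_\eta)=\vol\bigl((L_Y+\epsilon H_Y)|_{Y_0^\nu}\bigr)\ge\vol(L_0).
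\]
Letting $\epsilon\to0$ finishes the proof.
\end{proof}

\subsection{Proof of boundedness}
We use the following fact \cite[Theorem~A]{FKL16}. If $D$ is big, $E\ge0$ and $\vol(D-E)=\vol(D)$, then $E\le N_\sigma(D)$. In particular, $E=0$ if $D$ is nef.

\begin{proof}[Proof of Proposition~\ref{prop:bdd}]
Let $(X_i,\Ff_i,B_i)$ be a sequence in $\Mm$. In Steps 1--3 we find a subsequence on which a fixed multiple of $L_i$ is very ample, with fixed Hilbert polynomial.

\medskip
\textbf{Step 1.} We find a toroidal family of birational models.

By \cite[Theorem~10.1]{CLSS26}, lc structures with fixed dimension and parameter, coefficients in a finite set, and bounded positive volume are log birationally bounded. So, after passing to a subsequence and resolving, we have the following data: a smooth projective morphism $Z\to S$, a foliation tangent to its fibers, a reduced divisor $\Sigma$, and points $s_i\in S$. The variety $Z_{s_i}$ is birational to $X_i$, compatibly with the foliations. The divisor $\Sigma_{s_i}$ contains the strict transform of $B_i$ and the divisors exceptional over $X_i$. We may assume that each proper closed subset of $S$ contains only finitely many $s_i$.

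Let $H$ be relatively ample on $Z$. We compare divisors on common resolutions. Since $L_i$ is nef and lc, the negativity lemma gives
\[
\overline{L_i}\le\overline{K_{Z_{s_i}}^\lambda+(1+\lambda)\Sigma_{s_i}} .
\]
So $cH-L_i$ is pseudo-effective for a fixed $c$, and $L_i^{d-1}\cdot H$ is bounded. Since $L_i^d=v$, Siu's inequality \cite[Theorem~2.2.15]{Laz04} shows that $L_i-\epsilon H$ is big for a fixed $\epsilon>0$. Hence the general leaves on $Z_{s_i}$ have $H$-degree at most $w/\epsilon^r$.

By Lemma~\ref{lem:generic}(1), the foliation on $Z$ is algebraically integrable. Take a toroidal resolution $(W,\Theta)\to Z$ such that $\Theta$ contains the preimage of $\Sigma$. After shrinking $S$ and making a finite base change, we are in the setting of Lemma~\ref{lem:vol}. Write $W_i:=W_{s_i}$.

\medskip
\textbf{Step 2.} We compare linear systems.

For a toroidal divisor $u$, put $a_i(u):=A(u,L_i)$ if $u$ is a divisor on $X_i$, and $a_i(u):=0$ otherwise. These numbers lie in the finite set $\frac1p\mathbb Z\cap[0,1+\lambda]$. By Lemma~\ref{lem:tor}(2), the non-toroidal divisors of $X_i$ impose no condition on sections of $L^{\log}$. As $L_i$ is lc, we get, for $k$ divisible by $p$,
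\begin{equation}\label{eq:sections}
H^0(X_i,kL_i)=\{\sigma\in H^0(W_i,kL^{\log})\mid\ord_u\sigma\ge k\,a_i(u)\text{ for all toroidal }u\}.
\end{equation}
There are countably many $u$. Passing to a subsequence, we may assume that each $a_i(u)$ is eventually equal to a constant $a(u)$.

A toroidal divisor is a primitive vector of non-negative integers in one of finitely many cones. If $u\ge u'$ coordinatewise in the same cone, then $\ord_u\sigma\ge\ord_{u'}\sigma$. By Dickson's lemma, each level set of $a$ has finitely many minimal elements in each cone. Blow up toroidally so that all these elements are components of $\Theta$. For rational $\delta\in[0,1]$, put
\[
L_\delta:=L^{\log}-\sum_{D\subset\Theta}\max\{a(D),\delta\}D\ \ge\ K_W^\lambda .
\]
By \eqref{eq:sections},
\begin{equation}\label{eq:upper}
H^0(X_i,kL_i)\subset H^0(W_i,kL_0)\qquad\text{for }i\gg0 .
\end{equation}
Conversely, a section of $kL_\delta$ has order at least $k\max\{a(u),\delta\ord_u\Theta\}$ along every $u$. For $\delta>0$, only finitely many $u$ satisfy $\delta\ord_u\Theta<1+\lambda$. Hence
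\begin{equation}\label{eq:lower}
H^0(W_i,kL_\delta)\subset H^0(X_i,kL_i)\qquad\text{for }i\ge i(\delta).
\end{equation}

\medskip
\textbf{Step 3.} We use the fixed volume.

By Lemma~\ref{lem:vol}, the continuous function $\varphi(\delta):=\vol(L_\delta|_{W_s})$ does not depend on $s$. By \eqref{eq:upper} and \eqref{eq:lower}, we have $\varphi(\delta)\le v\le\varphi(0)$ for $\delta>0$. So $\varphi(0)=v$.

Fix one $i$ that satisfies \eqref{eq:upper}. Then $\overline{L_i}\le\overline{L_0|_{W_i}}$, and the volumes agree. So the difference lies in the negative part. Since $L_i$ is klt, every component $D$ with $a(D)=0$ appears in this difference. Hence $\varphi(\delta)=v$ for some $\delta>0$.

For this $\delta$, the structure $L_\delta$ is klt, so it has an ample model $X\to S$. For $i\gg0$, the fiber $X_{s_i}$ is the ample model of $L_\delta|_{W_i}$. By \eqref{eq:lower}, its polarization is at most $L_i$ on a common model, and the two have the same volume. So they are equal, and $X_i\cong X_{s_i}$ as polarized varieties. This gives the required subsequence.

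\medskip
\textbf{Step 4.} We conclude.

It follows that there is an $m_0$ such that $m_0L$ is very ample for every member of $\Mm$, with finitely many Hilbert polynomials. So all members occur in a family of triples over a scheme of finite type. Take the closure of the set of points whose fiber lies in $\Mm$. By Lemma~\ref{lem:generic}(2), each component of this closure has a dense open subset over which the family is a klt structure with all fibers in $\Mm$. Noetherian induction finishes the proof.
\end{proof}

\section{Construction of the moduli stack}\label{sec:stack}

Apply Theorem~\ref{thm:B}(1) to the families of Proposition~\ref{prop:bdd}. Let $f\colon X\to S$ be the disjoint union of the resulting families, so that $S$ is projective. From now on we take $m$ sufficiently divisible for the following to hold, with $\Ll=\Oo(mL_{X/S})$.
\begin{itemize}
\item $mL$ is Cartier for every member of $\Mm$, and Proposition~\ref{prop:nef} applies.
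\item On each fiber of $f$, the bundle $\Ll$ is very ample and its positive powers have no higher cohomology.
\item On each fiber, the section ring of $\Ll$ is generated in degree one, with relations in degree two.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:A}(1) and (2)]
Let $\mathcal N\subset\Pp_m$ be the reduced closure of $\Mm$. The family $f$ gives a morphism $g\colon S\to\mathcal N$ whose image consists of stable points. By construction and Chevalley's theorem, $\Mm\cap g(S)$ contains a dense open substack $\mathcal U\subset\mathcal N$. By Lemma~\ref{lem:generic}(2), Theorem~\ref{thm:B}(2) applies to any curve in $\mathcal N$ whose general point lies in $\mathcal U$.

\medskip
\textbf{Step 1.} We show that the stable points of $\mathcal N$ form an open set, equal to $g(S)$.

Let $U\to\mathcal N$ be a smooth morphism from a scheme of finite type, and let $u\in U$ be a stable point. Let $I$ be the closure in $U\times_{\mathcal N}S$ of the preimage of $\mathcal U$. Then $I\to U$ is separated and of finite type, with dense image. Choose a compactification $I\subset\bar I$ over $U$ in which $I$ is dense.

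Suppose that a point of $\bar I\setminus I$ lies over $u$. Choose a smooth pointed curve $(C,0)\to\bar I$ through this point, such that $C\setminus\{0\}$ maps into $I$ and lies over $\mathcal U$. The map $C\setminus\{0\}\to S$ extends over $0$, because $S$ is proper. We obtain two triples over $C$, one from $U$ and one from $S$. They are isomorphic over $C\setminus\{0\}$, and both special fibers are stable. By Theorem~\ref{thm:B}(2), the isomorphism extends. So $0$ maps into $I$, a contradiction.

Thus $I\to U$ is proper over a neighborhood of $u$, and hence surjective there. So $g(S)$ contains a neighborhood of every stable point. Therefore $\Mb=g(S)$ is open in $\mathcal N$, and it is of finite type.

\medskip
\textbf{Step 2.} We show that $\Mb$ is a proper Deligne--Mumford stack.

Let $U\to\Mb$ be a smooth chart and put $R:=U\times_{\Mb}U$. The preimage of $\mathcal U$ is dense in $R$, since $R\to U$ is smooth. The argument of Step 1 shows that $R\to U\times U$ is proper. This morphism is also affine. Indeed, an isomorphism of triples is determined by the induced isomorphism of the spaces $H^0(\Ll)$, and the linear isomorphisms that arise in this way form a closed subscheme.

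So the diagonal of $\Mb$ is finite. In characteristic zero it is then unramified, and $\Mb$ is a separated Deligne--Mumford stack. It is proper because $S\to\Mb$ is surjective.

\medskip
\textbf{Step 3.} We identify the klt locus.

Let $X_s$ be a normal fiber of $f$. The divisor $pL_{X/S}$ is integral, so it is Cartier on the smooth locus of $f$. Hence the boundary on $X_s$ has coefficients in $\frac1p\mathbb Z$. The foliation on $X$ is regular at a general point of $X_s$, by Step 4 in Section~\ref{sec:red}. So the leaf through such a point is contained in a limit of closures of general leaves, and its degree is at most $w$. Thus $\Mm$ is exactly the klt locus of $\Mb$.

This locus is dense, and it is constructible by Proposition~\ref{prop:bdd}. Let $(C,0)\to S$ be a smooth pointed curve whose special fiber is klt. The nearby fibers are normal and have leaf degree at most $w$. By Lemma~\ref{lem:generic}(2) and Proposition~\ref{prop:inv}(2), they are klt. So $g^{-1}(\Mm)$ is open. As $g$ is proper and surjective, $\Mm$ is open.
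\end{proof}

\section{Projectivity}\label{sec:proj}

By \cite{KM97}, the stack $\Mb$ has a coarse moduli space $\overline M$, which is a proper algebraic space. In the next two lemmas, $Z\to S$ is a morphism from a smooth projective variety such that $Z\to\overline M$ is generically finite onto its image. We again write $f\colon X\to Z$ for the pulled-back family. By Proposition~\ref{prop:nef}, the line bundle $\Ll$ and the vector bundle $\mathcal E:=f_*\Ll$ are nef. Put
\[
N:=m(d+1)+m\lambda(r+1)+1,\qquad \mathcal Q:=f_*\Ll^{\otimes N},\qquad q:=\operatorname{rank}\mathcal Q .
\]

\begin{lem}\label{lem:ample}
The line bundle $\det\mathcal Q$ is big.
\end{lem}

\begin{proof}
The formula
\[
s_0\wedge\dots\wedge s_k\longmapsto s_0^{k+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_k/s_0)
\]
defines a map $f^*\bigwedge^{k+1}\mathcal E\to\Omega_{X/Z}^k\otimes\Ll^{\otimes(k+1)}$. It is surjective because $\Ll$ is relatively very ample. Set
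\[
\mathsf W(\mathcal E):=\Bigl(\bigwedge\nolimits^{d+1}\mathcal E\Bigr)^{\otimes m}\otimes\Bigl(\bigwedge\nolimits^{r+1}\mathcal E\Bigr)^{\otimes m\lambda},
\]
a tensor construction of degree $N-1$. Composing with $\theta$ gives a map $\mathsf W(\mathcal E)\to\mathcal Q$, which determines $\theta$ on each fiber. Together with multiplication of sections, we get a surjection
\[
\beta\colon\Sym^N\mathcal E\oplus\mathsf W(\mathcal E)\longrightarrow\mathcal Q .
\]

Let $h:=\operatorname{rank}\mathcal E$. A frame $\mathbb C^h\cong\mathcal E_z$ turns $\ker\beta_z$ into a subspace of the fixed vector space $\mathsf V:=\Sym^N\mathbb C^h\oplus\mathsf W(\mathbb C^h)$. This defines a morphism $\Phi$ from the frame bundle of $\mathcal E$ to a Grassmannian.

The intersection of this subspace with the first summand cuts out $X_z\subset\mathbb P^{h-1}$. The whole subspace then recovers the map $\mathsf W(\mathbb C^h)\to H^0(X_z,\Oo(N))$, and hence $\theta$. So two frames with the same image under $\Phi$ differ by an isomorphism of triples. Automorphism groups are finite and $Z\to\overline M$ is generically finite. Therefore $\Phi$ is generically finite onto its image.

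Compactify the frame bundle by the bundle $\rho\colon\mathbb P\to Z$ of lines in $\mathcal E^{\oplus h}\oplus\Oo_Z$. On $\mathbb P$ there are tautological maps $\Oo(-1)^{\oplus h}\to\rho^*\mathcal E$ and $\Oo(-1)\to\Oo$. Use the second one to raise the degree of the summand $\mathsf W$ from $N-1$ to $N$. We get a map $\mathsf V\otimes\Oo(-N)\to\rho^*\mathcal Q$, whose maximal minors define $\Phi$. Hence $\rho^*\det\mathcal Q\otimes\Oo(Nq)$ is big.

Let $H$ be ample on $Z$. For some $l>0$, the $l$-th power of this line bundle has a non-zero section after twisting by $-\rho^*H$. Pushing forward gives a non-zero map
\[
\Sym^{lNq}(\mathcal E^{\oplus h}\oplus\Oo_Z)\longrightarrow(\det\mathcal Q)^{\otimes l}(-H).
\]
The source is nef, so the target is pseudo-effective. Thus $\det\mathcal Q$ is big.
\end{proof}

\begin{lem}\label{lem:CM}
The class $\Lambda$ is nef and big on $Z$.
\end{lem}

\begin{proof}
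It is nef because $\Ll$ is nef.

Let $X^{(q)}$ be the $q$-th fiber power over $Z$. It is reduced, and each of its components dominates $Z$. Let $D$ be the sum of the pullbacks of $Nc_1(\Ll)$ to $X^{(q)}$; it is nef and relatively ample. The inclusion $\det\mathcal Q\subset\mathcal Q^{\otimes q}$ gives a non-zero section of $D-f^*\det\mathcal Q$. So this class is effective on some component $X'$ of $X^{(q)}$. Intersecting with $D^{qd}$ and pushing forward, we see that
\[
f_*(D^{qd+1}\cdot X')-c\,\det\mathcal Q
\]
is pseudo-effective for some $c>0$. Every other component contributes a pseudo-effective class to $f_*(D^{qd+1})$. By Lemma~\ref{lem:ample}, the class $f_*(D^{qd+1})$ is big.

Finally, expand $D^{qd+1}$. A term has non-zero pushforward only if each of the $q$ factors occurs with exponent at least $d$. So $f_*(D^{qd+1})$ is a positive multiple of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A}(3) and~\ref{thm:C}]
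The nefness of $\Ll$ and $f_*\Ll$ follows from Proposition~\ref{prop:nef}, since $S\to\Mb$ is proper and surjective.

Some multiple of $\Lambda$ descends to a line bundle on $\overline M$. Every irreducible closed subspace of $\overline M$ is the generically finite image of a variety $Z$ as above. By Lemma~\ref{lem:CM}, $\Lambda$ has positive top self-intersection on it. The Nakai--Moishezon criterion for algebraic spaces \cite[Theorem~3.11]{Kol90} shows that $\Lambda$ is ample. In particular, $\overline M$ is projective.
\end{proof}

\section{Further discussions}\label{sec:disc}

\subsection{The choice of $m$}

\begin{rem}
The normalization of $\Mb$ does not depend on $m$. Indeed, taking tensor powers of $\Ll$ and $\theta$ maps the stack for $m$ to the stack for any multiple of $m$. This morphism is representable, because an automorphism of a stable triple is determined by its action on $X$. It is finite by Theorem~\ref{thm:C}. It is birational, because over $\Mm$ it is bijective and preserves automorphism groups.
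\end{rem}

\subsection{Open questions}
Theorem~\ref{thm:A} compactifies the klt locus. It says nothing about stable triples that are not limits of klt ones.

\begin{ques}
Does Theorem~\ref{thm:B} hold when the general fiber is only log canonical?
\end{ques}

The bound on the leaf degree is what makes the foliation on the total space of a family algebraically integrable. Without it, integrable foliations can be dense in a family whose very general member is not integrable \cite{PS19}. For adjoint structures that are not algebraically integrable, the minimal model program has been developed on surfaces \cite{SS23,CZ26} and in corank one on threefolds \cite{MV26}.

\begin{ques}
Does Theorem~\ref{thm:A} hold for arbitrary foliations, with no condition on the leaves?
\end{ques}

\end{document}
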